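\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sn}[1]{{\mathbb{S}^{#1}}}
\newcommand{\hn}[1]{{\mathbb{H}^{#1}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ba}{\bar a}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sC}{{\mathsf C}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}

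\title{Complete embedded CMC surfaces of infinite topology in hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $H>0$, each orientable hyperbolic 3-manifold of
finite volume contains a complete, embedded, nonproper surface of infinite
genus with constant mean curvature $H$. The same holds in $\R^3$, $\hn3$ and $\sn3$.
\end{abstract}

\section{Introduction.}

The theory of surfaces of constant mean curvature $H$ in hyperbolic
3-manifolds of finite volume was developed by Collin, Hauswirth, Mazet and
Rosenberg~\cite{chmr,chr} for $H=0$ and by Meeks and Ramos~\cite{mr1,mr2} for
$H>0$. According to~\cite{mr2}, when $H\geq1$ every complete embedded surface
of finite topology in such a manifold is compact. That paper proves this for
proper surfaces, quotes a theorem of Meeks and Tinaglia to pass from proper to
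complete ones, and ends by asking for proper examples of infinite topology.

We settle the case of infinite topology for complete surfaces.

\begin{theorem}\label{main}
Let $N$ be an orientable, complete hyperbolic 3-manifold of finite volume and
let $H>0$. Then $N$ contains a complete, connected, embedded surface of
constant mean curvature $H$ with infinite genus and one end. This surface is
properly embedded in an open tube, as thin as desired, about a closed geodesic,
and it accumulates at every point of the boundary of the tube.
\end{theorem}

The construction applies equally to the simply connected space forms.

\begin{theorem}\label{forms}
Let $H>0$. Every sufficiently thin open tube about a complete geodesic of
$\R^3$, $\hn3$ or $\sn3$ contains a complete, connected, embedded surface of
constant mean curvature $H$ which accumulates at every point of the boundary
of the tube. In particular, this surface is not proper in the ambient space.
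\end{theorem}

Thus the embedded Calabi--Yau problem for nonzero constant mean curvature has a
negative answer when the topology is unrestricted. In $\R^3$, complete embedded
surfaces of finite topology are proper, by Colding and Minicozzi~\cite{cm} for
$H=0$ and by Meeks and Tinaglia~\cite{mt} for $H>0$. Coskunuzer, Meeks and
Tinaglia~\cite{cmt} found nonproper embedded planes in $\hn3$ for $H<1$, and
there are complete bounded \emph{immersed} surfaces with $H=0$ in
$\R^3$~\cite{na} and with $H=1$ in $\hn3$~\cite{al}. We know of no earlier
complete, embedded, nonproper surface with $H>0$ in $\R^3$ or with $H\geq1$ in
a hyperbolic 3-manifold.

Our surface is an infinite stack of tori joined by catenoidal necks. At widely
spaced steps, the number of necks per torus is multiplied by four. Between the
$n$-th step and the next, the stack rises by about $n^{-2}\log n$, while a
curve crossing it has length at least about $1/n$; Nadirashvili~\cite{na}
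exploits the same contrast between two series. Stacks of this kind and their
balancing equations come from Traizet~\cite{tr1,tr2}; see
also~\cite{ct,wi}. We model the sheets on Green's functions as Kapouleas and
McGrath do~\cite{km}, use a many-sheeted version of the energy of Chu and
Stern~\cite{cs}, and attach the necks by matching Cauchy data as
in~\cite{mp}. The new difficulty is that the surface has only the periodicity
of its coarsest level, so the balancing equations must be inverted uniformly
in the number of necks. Lemma~\ref{coercive} does this for an explicit
configuration.

Our examples are not proper in $N$, so the question of~\cite{mr2} for proper
surfaces is not answered here.

\section{Proof of Theorems~\ref{main} and~\ref{forms}.}

Both theorems are consequences of the proposition below, whose proof occupies
the rest of the paper. Consider a smooth metric $g=dz^2+g_z$ on
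$\R^2\times(-z_0,z_0)$, where each $g_z$ is invariant under translations and
$g_0=dx^2+dy^2$. Let $\sigma(z)=\sqrt{\det g_z}$, and assume that the mean
curvature $\kappa=\sigma'(0)/2$ of $\{z=0\}$ is positive.

\begin{proposition}\label{stack}
There are absolute constants $\lambda_0,\delta_0>0$ with the following
property. If $0\leq H\leq\delta_0\kappa$, then for all sufficiently small $s>0$
and all $\lambda\in[\lambda_0,2\lambda_0]$ there is a complete, connected,
embedded surface in $\R^2\times(-z_0/2,0)$ with constant mean curvature $H$,
invariant under $\Lambda=s\Z\times\lambda s\Z$. It consists of sheets numbered
$j=1,2,\dots$, each joined to the next by annuli. Each sheet is a graph over
the complement of a periodic family of disjoint disks. As $j\to\infty$, the
radii of the disks and the heights of the sheets and annuli tend uniformly to zero.
\end{proposition}

\begin{proof}[Proof of the theorems]
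By Adams, Hass and Scott~\cite{ahs}, every orientable hyperbolic 3-manifold of
finite volume contains a simple closed geodesic. Let $\ell$ be its length and
$\vartheta\in(0,2\pi]$ its rotation angle. Around it the metric is
$d\varrho^2+\sinh^2\!\varrho\,d\phi^2+\cosh^2\!\varrho\,dt^2$, with $(\phi,t)$
taken modulo the lattice generated by $(2\pi,0)$ and $V_1=(\vartheta,\ell)$.
For a large integer $k$, the vectors $V_1$ and $V_2=(\vartheta-2\pi k,\ell)$
are orthogonal at the radius $\varrho_k$ given by
$\tanh^2\varrho_k=\ell^2/(\vartheta(2\pi k-\vartheta))$. Since $\varrho_k\to0$,
we may fix $k$ with $H\leq\delta_0\coth2\varrho_k=\delta_0\kappa$.

Put $z=\varrho-\varrho_k$ and let $\Lambda$ be generated by $V_1/(kk_1)$ and
$V_2/(kk_2)$. This lattice contains the original one, and it is of the form
required in Proposition~\ref{stack} for suitable large integers $k_1,k_2$.
The resulting surface descends to $N$. There each sheet is a torus with
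finitely many holes, and the sheets beyond any given one, with the annuli
between them, form a connected set. This gives Theorem~\ref{main}.

For Theorem~\ref{forms}, the directions $\partial_\phi$ and $\partial_t$ are
orthogonal at every radius, and again $\kappa\to\infty$ as $\varrho\to0$. We
take $\Lambda$ to contain $(2\pi,0)$, and also $(0,2\pi)$ in the case of $\sn3$.
\end{proof}

\section{The positions of the necks.}\label{secconf}

Rescale so that $\kappa=1$ and let $T=\R^2/\Lambda$. We choose $\lambda_0$
first, then $\delta_0\leq1/2$, and $s$ last. The constants $C,c>0$ may depend on
$\lambda_0$, but not on $s$, $H$ or any index. In Sections~\ref{secconf}
and~\ref{seclin} they do not depend on $g$.

Let $n_0=s^{-1/2}$, $\Lambda_n=2^{-n}\Lambda$ and $J_0=1$. For $n\geq1$, let
$J_n$ be an even integer nearest to $2^nn_0^2/(n_0+n)$. The integers
$J_n\leq j<J_{n+1}$ form the $n$-th \emph{stage}, and for them we put
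\[
d_j=2^{-n}s,\qquad \theta_j=jd_j,\qquad \ve_j=\frac1{n_0+\log j},\qquad
L_j=\log\frac1{\ve_j}.
\]
Then $c\ve_j^2\leq\theta_j\leq C\ve_j$, and $\theta_j\geq c\ve_j$ when
$j\geq n_0$. Summing stage by stage gives
\begin{equation}\label{series}
\sum_jd_j=\infty,\qquad \sum_{l\geq j}\theta_ld_lL_l\leq C\ve_jL_j .
\end{equation}

The necks joining sheets $j$ and $j+1$ are indexed by the $j$-th \emph{level}
$P_j\subset T$. With $\beta$ close to $1/4$, it is the image of
\[
\begin{array}{ll}
d_j\,(\Z\times\lambda\Z)&\text{if $j$ is even},\\[2pt]
d_j\,\big(\Z\times\lambda(\tfrac12+\Z)\big)&\text{if $j$ is odd and $j\neq J_{n+1}-1$},\\[2pt]
d_j\,\big((\pm\beta+\Z)\times\lambda(\tfrac12+\Z)\big)&\text{if $j=J_{n+1}-1$}.
\end{array}
\]
We regard the levels as disjoint index sets, write $p_i$ for the position of
$i$, and set $P_0=\emptyset$. A \emph{row} is the part of a level on a line
$y=\text{const}$. At each change of stage we call the levels $J_{n+1}-2$,
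$J_{n+1}-1$ and $J_{n+1}$ respectively $\sA$, $\sB$ and $\sC$. Every second row
of $\sC$ shares its line with a row of $\sB$, and their points alternate. We
call these lines, and these points of $\sC$, \emph{crowded}.

Let $I_j=P_{j-1}\cup P_j$ be the set of necks on sheet $j$, and put $e_{ij}=1$
for $i\in P_j$ and $e_{ij}=-1$ for $i\in P_{j-1}$. Define
\[
\kappa_j=1+(-1)^jH,\qquad K_j=\sum_{l\leq j}\kappa_l,\qquad
\ba_j=\frac{K_j|T|}{\pi\,\#P_j},
\]
so that $\ba_j$ is comparable to $\theta_jd_j$. The neck $i\in P_j$ will have
size $a_i=\ba_j+\alpha_i$ and position $p_i'=p_i+\xi_i$. We call $e_{ij}a_i$ its
\emph{charge} on sheet $j$, and we call $X=(\alpha,\xi)$ \emph{neutral} if
$\alpha$ has sum zero on each level.

For neutral $X$, the equation
\begin{equation}\label{poisson}
\Delta u_j=2\kappa_j-2\pi\sum_{i\in I_j}e_{ij}a_i\delta_{p_i'}
\end{equation}
is solvable on $T$. Let $u_j^i=u_j+e_{ij}a_i\log|\cdot-p_i'|$. Let $G$ satisfy
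$-\Delta G=2\pi(\delta_0-1/|T|)$ and $G(p)+\log|p|\to0$ as $p\to0$, and
consider the formal sum
\[
W=\sum_j\ \sum_{\{i,l\}\subset I_j}e_{ij}e_{lj}a_ia_l\,G(p_i'-p_l')
+\sum_ia_i^2\Big(\log\frac2{a_i}+\frac12\Big).
\]
For $i\in P_j$ we have
\begin{equation}\label{gradW}
\frac{\partial W}{\partial\alpha_i}=(u_j^i-u_{j+1}^i)(p_i')+2a_i\log\frac2{a_i},
\qquad
\frac{\partial W}{\partial\xi_i}=a_i\nabla(u_j^i-u_{j+1}^i)(p_i'),
\end{equation}
the first identity holding up to a constant on each level. Put $q=e^{-\pi\lambda}$.

\begin{lemma}\label{balance}
For large $\lambda$ there is $\beta$ with $\cos2\pi\beta=8q+O(q^2)$ such that,
at $X=0$, the force $\partial W/\partial\xi_i$ is $O(\theta_j^2d_j/j)$ on the
levels $\sB$ and vanishes on all other levels.
\end{lemma}

\begin{proof}
A point not in $\sB$ is a center of symmetry of its own level and of both
adjacent ones, so its force vanishes. On $\sB$ the $y$-component vanishes by
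reflection, and the $x$-components at $\pm\beta$ are opposite. The sizes on
$\sA,\sB,\sC$ are in the ratio $4:2:1$, up to a factor $1+O(1/j)$. Take $d_j$ as
unit of length. A row of unit charges at the integers produces the horizontal
field $\operatorname{Re}\pi\cot\pi(x+iy)$. For the exact ratio $4:2:1$, the
force at $\beta$ is therefore proportional to
\[
4\pi\cot2\pi\beta-2\pi\cot2\pi\beta-16\pi q\sin2\pi\beta+O(q^2).
\]
The three terms come from the point's own row, from the crowded row, and from
the two nearest rows of $\sA$. This continuous function has a zero as stated.
\end{proof}

\section{The equations.}\label{seceq}

For $i\in P_j$, let $\DD_i$ be the disk of radius $r_j=d_j/100$ about $p_i$. Let
$\omega_i$ be a radial bump of integral one supported in $\DD_i$, and let
$\gamma_i$ be the solution of $-\Delta\gamma_i=2\pi(\delta_{p_i}-\omega_i)$ that
vanishes outside $\DD_i$. On sheet $j$ fix a partition of unity
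$(\chi_{ij})_{i\in I_j}$, smooth at scale $d_j$, such that $\chi_{ij}=1$ on
$2\DD_i$ and $\chi_{ij}$ is supported within $Cd_j$ of $p_i$. These choices are
made to respect the symmetries of the two levels. Everything below is assumed
symmetric under the isometry $(p,z)\mapsto(-p,z)$; in particular $\xi$ is odd.

The unknown is $U=(v,\alpha,\xi)$, where $v_j$ is a continuous function on $T$,
of class $C^{2,1/2}$ on each side of the circles $\partial\DD_i$, $i\in I_j$. It
determines a map $\Psi_j$ and a function $u_j$ by
\[
\Psi_j=\mathrm{id}+\sum_{I_j}\chi_{ij}\xi_i,\qquad
u_j\circ\Psi_j=\bar v_j+v_j+\sum_{I_j}e_{ij}a_i\gamma_i .
\]
Here $\bar v_j$ is the function of mean zero for which~\eqref{poisson} holds at
$U=0$. By periodicity, $\bar v_j=O(\ba_j)$ with all derivatives at scale $d_j$.

We take H\"older norms on sheet $j$ at scale $d_j$, separately on each side of
the circles. For $i\in P_j$, with all terms taken over the disk of radius
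$5\lambda d_j$ about $p_i$, put
\[
|U|_i=\max_{l\in I_j}\Big(\frac{|\alpha_l|}{\ba_j}+\frac{|\xi_l-\xi_i|}{d_j}\Big)
+\frac{\|\nabla v_j\|_{C^{1,1/2}}}{\theta_j}+\frac{\|v_j\|_{C^0}}{\ve_j^{1/2}} .
\]
We work where $\sup_i|U|_i\leq c_0$, for a small fixed $c_0$. Then $\Psi_j$ is a
diffeomorphism. Note that only differences of $\xi$ are required to be small.

\subsection*{The model equations.}
Let $z_{ij}$ be the mean of $u_j$ on $\partial\DD_i+\xi_i$, and set
\begin{gather*}
\Gamma_j(a)=2a\log(2r_j/a)+\tfrac12(\kappa_{j+1}-\kappa_j)r_j^2,\\
S_j^0=\big(2\kappa_ju_j+\tfrac12|\nabla u_j|^2\big)I-\nabla u_j\otimes\nabla u_j .
\end{gather*}
The model map $\cM(U)$ has one component for each sheet $j$ and two for each $i\in P_j$:
\begin{align*}
\cM_1&=\dv\big(A_j\nabla(\bar v_j+v_j)\big)-2\kappa_j\det d\Psi_j
+2\pi\sum_{I_j}e_{lj}a_l\omega_l,\\
\cM_2&=z_{ij}-z_{i,j+1}+\Gamma_j(a_i),\\
\cM_3&=-\frac1{2\pi}\sum_{l=j,j+1}\int_TS_l^0\,\nabla(\chi_{il}\circ\Psi_l^{-1}),
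\end{align*}
where $A_j=\det(d\Psi_j)(d\Psi_j^Td\Psi_j)^{-1}$. The equation $\cM_1=0$ is the
pullback of~\eqref{poisson}. When it holds, $S_j^0$ is divergence free off the
points $p_i'$, and its flux around $p_i'$ is $2\pi e_{ij}a_i\nabla u_j^i(p_i')$.
With the mean value property, this shows that $\cM_2$ and $\cM_3$ are then the
two expressions in~\eqref{gradW}. Let $\cL$ be the derivative of $\cM$ at $U=0$.

A \emph{datum} is a collection $Y=(\mathbf g_j,f_j,m_i,\mathbf t_j,\mathbf b_i)$.
It stands for the right-hand side
\[
\Big(\dv\mathbf g_j+f_j,\quad m_i,\quad
\sum_{l=j,j+1}\int_T\mathbf t_l\nabla\chi_{il}+\mathbf b_i\Big),
\]
where the divergence is distributional and $\mathbf t_l$ is a matrix field. Its
size near $i\in P_j$ is
\[
|Y|_i=\frac{\|\mathbf g_j\|_{C^{1,1/2}}}{\theta_j}+\|f_j\|_{C^{0,1/2}}
+\frac{|m_i|}{\ba_j}+\frac{\|\mathbf t_j\|_{C^0}}{\theta_j^2}
+\frac{|\mathbf b_i|}{\ba_jd_j}.
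\]

\subsection*{The exact equations.}
We orient even sheets upward and odd sheets downward. Sheet $j$ then has mean
curvature $H$ when its graph function solves $\dv F_{j,\nabla u}=F_{j,u}$, where
\[
F_j(u,\nabla u)=\sigma(u)\sqrt{1+|du|_{g_u}^2}+2(-1)^jH\int_0^u\sigma .
\]
The next lemma supplies the necks. In it we center $\DD=\DD_i$, $i\in P_j$, at
the origin, write $\rho$ for the distance to the origin, and drop the index $j$
from $r,\ba,\theta,\ve,L$.

\begin{lemma}\label{neck}
Let $\ba/2\leq a\leq2\ba$ and $|z|\leq C\ve^{1/2}$. For $l=j,j+1$ let $h_l$ be
harmonic on $\DD$, with $h_l(0)=0$ and $\|h_l\|_{C^{2,1/2}}\leq C\ba$. Then there
are a number $\Gamma$, a vector $\mu\in\R^3$ and an embedded annulus over $\DD$
with the following properties:
\begin{enumerate}
\item It lies between the heights $z-C\ba$ and $z+\Gamma+C\ba$. Near $\partial\DD$
it consists of two graphs $\tilde u_j,\tilde u_{j+1}$, with boundary values
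$z+h_j$ and $z+\Gamma+h_{j+1}$.
\item Its mean curvature is $H+\zeta\av{\mu,\nu}$, where $\nu$ is the unit normal
and $\zeta\geq0$ is supported near the waist. Moreover
$\int\zeta\av{\mu,\nu}\av{\partial_z,\nu}=0$.
\item The functions
$E_l=F_{l,\nabla u}(\tilde u_l,\nabla\tilde u_l)\cdot\partial_\rho
-(\partial_\rho h_l+\kappa_lr-e_{il}a/r)$ on $\partial\DD$ satisfy $\oint E_j=0$.
The quantities
\[
\frac{\Gamma-\Gamma_j(a)}{\ba},\qquad \frac{E_l}{\theta}\in C^{1,1/2},\qquad
\frac1{r^2}\oint E_{j+1}
\]
are $O(\ve^{1/4})$ in $C^3$ as functions of $(a/\ba,\,z/\ve^{1/2},\,h_j/\ba,\,h_{j+1}/\ba)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the catenoid $(a\cosh t\,e^{i\phi},\,z+a\ell+at)$, $|t|\leq\ell$, where
$a\cosh\ell=r$; thus $\ell=\log(2r/a)+O(\theta^2)\leq CL$. Displace it by
$a\psi$ along a unit field which is the Euclidean normal
$(-\sech t\,e^{i\phi},\tanh t)$ for $|t|\leq\ell-2$ and is $\pm\partial_z$ for
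$\pm t\geq\ell-1$. To compare different values of $a$, identify the parameter
cylinders by maps that preserve $\rho$ near the boundary and preserve $t$
beyond a fixed distance from it. Let $\eta(t)$ be odd, zero near $0$ and equal
to $1$ for $t\geq1$, and let $l=j$ for $t<0$ and $l=j+1$ for $t>0$.

The mean curvature minus $H$, multiplied by $\pm2\rho^2/a$, equals
\[
\mathcal J\psi-2\eta\kappa_l\rho^2/a+O(|\psi|^2\sech^2t)+O(\ve^{1/2}),\qquad
\mathcal J=\partial_t^2+\partial_\phi^2+2\sech^2t .
\]
Here $|\psi|$ is the local $C^{2,1/2}$ norm on the cylinder, assumed at most
$\min(C,c\cosh t)$. The first and third terms are the Euclidean expansion. The
second comes from $H$ and the mean curvature of the planes $z=\text{const}$.
The last accounts for $g_z-g_0=O(\ve^{1/2})$ and for the change of the normal
field; we use that the curvatures are $O(a/\rho^2)$ and that $r^2\leq Ca$. The
expansion may be differentiated in $\psi$ and in the normalized parameters.
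The function $\psi_0=\eta\,(h_l+\kappa_l\rho^2/2)/a$ is $O(\rho/r)$, so it solves
the equation up to $O(\ve^{1/2})$, and the linearization at $\psi_0$ is
$\mathcal J+O(\ve^{1/2})$.

Fix an even bump $\zeta(t)$ and consider
\[
\mathcal J\psi+\zeta\cosh t\,(\mu_1\cos\phi+\mu_2\sin\phi)=f,
\]
with $\psi$ constant on each boundary circle. In the Fourier modes $|m|\geq2$
the Dirichlet problem is coercive. In mode $0$ we solve the initial value
problem from $t=0$, using the Jacobi fields $\tanh t$ and $t\tanh t-1$. In the
modes $\pm1$ we solve Dirichlet problems on $[0,\ell]$ and $[-\ell,0]$. These are
uniformly coercive because $\tanh t$ does not vanish for $t\neq0$. We then choose
$\mu_1,\mu_2$ to match the derivatives at $t=0$; by the maximum principle their
coefficient is bounded away from zero. With the Schauder estimates, this gives
a right inverse of norm at most $CL^C$.

The integral condition in item~2 determines $\mu_3$ as a small linear function of
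$\mu_1,\mu_2$. The contraction principle now gives a solution
$\psi=\psi_0+O(\ve^{1/2}L^C)$, with the same bound for the derivatives of the
correction in the parameters. The lower mean height and the lower flux differ
from the required ones by $O(\ba\ve^{1/2}L^C)$, and we correct them by a change
of the parameters $z$ and $a$ of that size.

It remains to estimate $\oint E_{j+1}$. By the first variation formula for
$\partial_z$, the sum of the two vertical fluxes is the integral over the
annulus of $\dv\partial_z+2H\av{\nu,\partial_z}$, the divergence being tangential.
The term in $\mu$ drops out by item~2. This integral is
$4\pi r^2+O(\ve^{1/4}r^2)$, and $4\pi r^2=2\pi(\kappa_j+\kappa_{j+1})r^2$.
\end{proof}

Given $U$, apply Lemma~\ref{neck} on each disk $\DD_i+\xi_i$, $i\in P_j$, with
$a=a_i$, $z=z_{ij}$ and $h_l=u_l-z_{il}$ on the boundary. Define
$\cN(U)$ from $\cM(U)$ by three changes.
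\begin{enumerate}
\item Add to $\cM_1$ the pullback by $\Psi_j$ of the density $\dv\mathbf g+f$.
Outside the disks, $\mathbf g=F_{j,\nabla u}-\nabla u_j$ and $f=2\kappa_j-F_{j,u}$.
Inside a disk, $f$ is constant and $\mathbf g$ is the gradient field with
$\dv\mathbf g+f=0$ and normal component $E_j$, the error of that neck on sheet $j$.
\item In $\cM_2$, replace $\Gamma_j(a_i)$ by $\Gamma$.
\item In $\cM_3$, replace $S_l^0$ by $S_l=F_lI-\nabla u_l\otimes F_{l,\nabla u}$.
\end{enumerate}

\begin{lemma}\label{structure}
We have $\cN(U)=\cM(0)+\cL U+\cR(U)$, where $\cR(U)$ is a datum. Near
$i\in P_j$, it is a function of the normalized quantities in $|U|_l$ for
boundedly many neighbors $l$ of $i$. This function is bounded in $C^3$, and its
value and first derivative at $0$ are $O(\ve_j^{1/4})$. For $j\geq J_n+2$, the
maps $\cL$ and $\cR$ commute with the translations of $\Lambda_n$.
\end{lemma}

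\begin{proof}
Inside the disks use Lemma~\ref{neck}. Outside them, $|u_j|\leq C\ve_j^{1/2}$ and
$|\nabla u_j|\leq C\theta_j$, so $\mathbf g=O(\ve_j^{1/2}\theta_j)$ and
$f=O(\ve_j^{1/2})$. In the third equation, we put $S_l-F_l(u_l,0)I$ into
$\mathbf t_l$ and the contribution of $F_l(u_l,0)I$ into $\mathbf b_i$. That
contribution is unchanged if we subtract the constant $F_l(z_{il},0)$, and
\[
F_l(u_l,0)-F_l(z_{il},0)=2\kappa_l(u_l-z_{il})+O(\ve_j^{1/2}\ba_j).
\]
Thus $\cN-\cM$ is $O(\ve_j^{1/4})$ in $C^3$. The nonlinear part of $\cM$ is read
off from its definition in the same way, with the quadratic part of
$\det d\Psi_j$ placed in $f_j$. No logarithm appears, since $\Gamma_j''(a)=-2/a$.
\end{proof}

\begin{lemma}\label{surface}
If $\cN(U)=0$ and $\sup_i|U|_i\leq c_0$, then the graphs of the $u_j$ outside the
disks, together with the annuli, form a surface as in Proposition~\ref{stack}.
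\end{lemma}

\begin{proof}
The second equation says that sheets and annuli have the same boundary curves.
The first says that the sheets have mean curvature $H$ and that
$F_{j,\nabla u}\cdot\partial_\rho$ agrees on both sides of these curves. By
convexity of $F_j$ in $\nabla u$, the union is $C^1$. Since $\dv S_j=0$ on the
sheets, the third equation says that the total flux of $S_j$ and $S_{j+1}$
through the boundary of each annulus vanishes. Horizontal translations are
isometries, so the first variation formula gives
$\int\zeta\av{\mu,\nu}\av{V,\nu}=0$ for $V=\partial_x,\partial_y$. This also holds
for $\partial_z$, hence for $V=\mu$, and so $\zeta\av{\mu,\nu}=0$. The surface
has mean curvature $H$, and it is smooth by elliptic regularity.

Let $w_j=(\bar v_j+v_j)\circ\Psi_j^{-1}$. Sheet $j$ lies in the graph of $w_j$,
and $w_j\to0$ uniformly. Every point of $T$ is within $Cd_j$ of a neck of level
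$j$, and $|\nabla w_j|\leq C\theta_j$. Hence $w_{j+1}-w_j\geq c\ba_jL_j$
everywhere. An annulus of level $j$ lies between $w_j-C\ba_j$ and
$w_{j+1}+C\ba_j$, and the disks of two consecutive levels are disjoint. As $L_j$
is large, the surface is embedded and lies in $\{z<0\}$.

Finally, in the quotient by $\Lambda$, a divergent curve must cross all but
finitely many sheets $j$ from a disk of level $j-1$ to a disk of level $j$.
Each crossing has length at least $cd_j$, so the surface is complete by~\eqref{series}.
\end{proof}

\section{The linearized equations.}\label{seclin}

In this section, squared norms and quadratic forms are taken per unit area of
$T$. We write $\|\cdot\|_{-1}$ for the norm dual to $\|\nabla\cdot\|_{L^2}$, and
$\av{U}_j$, $\av{Y}_j$ for the root mean square of $|U|_i$, $|Y|_i$ over $P_j$.
Let $\mathcal S_j(\xi)=\theta_j^2\sum|\xi_i-\xi_l|^2$, summed over the pairs in
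$I_j$ at distance at most $10\lambda d_j$. For neutral $X$ put
\begin{align*}
[X]_j^2&=\Big\|\sum_{I_j}e_{ij}\alpha_i\omega_i\Big\|_{-1}^2
+L_j\sum_{P_j}\alpha_i^2+\mathcal S_j(\xi)+d_j^2\sum_{I_j}|\xi_i|^2,\\
Z_j(X)^2&=\Big\|\sum_{P_j}\alpha_i\omega_i\Big\|_{-1}^2+\theta_j^2\sum_{P_j}|\xi_i|^2 .
\end{align*}
Each $\|\cdot\|_{-1}^2$ term dominates $c\sum\alpha_i^2$. Let $\cV$ be the
completion of the finitely supported neutral $X$ in the norm
$(\sum[X]_j^2)^{1/2}$. A level $j<J_1-1$ is a single point fixed by the symmetry,
so a neutral $X$ vanishes there. Hence only indices with $\theta_j$ comparable to
$\ve_j$ play a role in $\cV$.

Let $\xi_j$ be the function equal to $\xi_i$ on the Voronoi cell of $p_i$ in
$P_j$. Then $j^2\|\xi_j-\xi_{j-1}\|^2\leq C\mathcal S_j$. Hardy's inequality,
applied to $\xi$ from $j=\infty$ and to $\alpha$ from $j=0$, gives on $\cV$
\begin{equation}\label{hardy}
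\sum_j\|\xi_j\|^2\leq C\sum_j\mathcal S_j(\xi),\qquad
\sum_jj^{-2}Z_j(X)^2\leq C\sum_j[X]_j^2 .
\end{equation}

For neutral $X$, the equation $\cL_1U=0$ determines $v_j$ up to a constant, and
$\|\nabla v_j\|_{L^2}\leq C[X]_j$. Substitute $v$ into $\cL_2,\cL_3$ and pair with
a neutral $X'$. By~\eqref{gradW}, the result is the Hessian $Q(X,X')$ of $W$ at
$0$. Let $Q_j$ collect the terms coming from sheet $j$ and the diagonal term
$\Gamma_j'(\ba_j)\sum_{P_j}\alpha_i\alpha_i'$. The trace and Poincar\'e
inequalities give
\begin{equation}\label{bounded}
Q=\sum_jQ_j,\qquad |Q_j(X,X')|\leq C[X]_j[X']_j .
\end{equation}

The form $Q$ is indefinite, but we can identify its positive and negative
directions. For a real function $\phi$ on the necks, let $\phi^+$ be obtained by
replacing its value at each crowded point by the mean of its values at the two
adjacent points of $\sB$. Let $\phi^-=\phi-\phi^+$. For $\xi=(\phi,\psi)$ define
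\[
X^*=(\alpha,\ \phi^+-\phi^-,\ \psi^--\psi^+).
\]
This is a bounded involution of $\cV$, and $Z_j(X^*)\leq C(Z_j(X)+Z_{j-1}(X))$.

\begin{lemma}\label{coercive}
If $\lambda_0$ is large and $\delta_0$ and $s$ are small, then
$Q(X,X^*)\geq c\sum_j[X]_j^2$ for all $X\in\cV$.
\end{lemma}

\begin{proof}
Write $Q(X)=Q(X,X)$.

\medskip\noindent\emph{Step 1. Reduction to the positive directions.}
We have $\Delta G=2\pi/|T|$ off the origin, and $\xi$ has sum zero on each level.
Hence, if $\xi^\perp$ is $\xi$ rotated by a right angle,
\begin{equation}\label{trace}
Q(0,\xi)+Q(0,\xi^\perp)=\frac{4H}\pi\sum_j(-1)^jK_j\|\xi_j\|^2
=O(H)\sum_j\mathcal S_j(\xi).
\end{equation}
For the last bound, group consecutive terms and use~\eqref{hardy}. Now
$Q(X,X^*)=Q(\alpha,\phi^+,\psi^-)-Q(0,\phi^-,\psi^+)$, and $(\phi^-,\psi^+)$ is the
rotation of $(\psi^+,-\phi^-)$. So, for small $\delta_0$, it suffices to prove
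$Q(X)\geq c\sum[X]_j^2$ when $\phi=\phi^+$ and $\psi=\psi^-$. This is clear when
$\xi=0$, because $L_j$ is large. By~\eqref{hardy} and~\eqref{bounded}, we then only need
\begin{equation}\label{goal}
Q(\alpha,\phi,\psi)\geq c\sum_j\mathcal S_j(\xi)
\qquad\text{for }\phi=\phi^+,\ \psi=\psi^- .
\end{equation}

On sheet $j$ we take $d_{j-1}$ as unit of length, so that consecutive lines are
$\lambda/2$ apart, and we scale the charges to be of order one. The units of
adjacent sheets differ by bounded factors. In the rest of the proof, constants
are absolute unless their dependence is shown. We fix a small $k_0$, and $o(1)$
refers to $\lambda\to\infty$. Let $E$ be the sum of the squared differences of
$\phi$ between consecutive points of all rows.

\medskip\noindent\emph{Step 2. Low frequencies.}
Until Step~5 let $\psi=0$. Take an even cutoff $0\leq\chi\leq1$, equal to $1$ for
$|k|\leq k_0/2$ and to $0$ for $|k|\geq k_0$. Split $G$ by the Fourier multipliers
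$\chi$ and $1-\chi$ in the variable $x$. The second part is the periodization of
\[
K(x,y)=\int(1-\chi(k))\frac{e^{-|ky|}}{2|k|}e^{ikx}\,dk .
\]
Away from the origin, the derivatives of $K$ that we use are bounded by
$C(k_0)(1+|x|)^{-6}e^{-k_0|y|/4}$.

The low frequency potential of the unperturbed charges does not depend on $x$.
So the first part of $G$ contributes to $Q$ the nonnegative quantity
\[
P=\frac1{2\pi}\sum_{\text{sheets}}\sum_k\chi(k)\int\big(|\varphi_k'|^2+k^2|\varphi_k|^2\big)\,dy,
\]
where $\varphi_k(y)$ are the Fourier coefficients of the potential $\varphi$ of
$\sum e_{ij}(\alpha_i-\ba\phi_i\partial_x)\delta_{p_i}$. Between the lines,
$\varphi_k''=k^2\varphi_k$. Hence, for $\lambda\geq1/k_0$,
\begin{equation}\label{low}
\sum_{\text{sheets}}\sum_{\text{lines}}\sum_k\chi(k)\,|\varphi_k'(y\pm0)|^2\leq Ck_0P .
\end{equation}
The jump of $\varphi_k'$ across a line is $-2\pi$ times the Fourier coefficient of
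the charge on it, so these coefficients obey the same bound.

The remaining terms containing $\alpha$ add up to at least
\[
c\sum L_j\alpha_i^2-C(k_0,\lambda)\sum_j\Big(\sum_{I_j}\alpha_i^2
+\big(\mathcal S_j\sum_{I_j}\alpha_i^2\big)^{1/2}\Big).
\]
Since $s$ is chosen last, the first sum absorbs the others, and any later error
$C(k_0,\lambda)\sum\alpha_i^2$, at the cost of an arbitrarily small multiple of
$\sum\mathcal S_j$. What is left is the sum over all sheets of
\begin{equation}\label{high}
\sum_{\{i,l\}}c_ic_l\,K_{xx}(p_i-p_l)\,(\phi_i-\phi_l)^2,
\end{equation}
where $c_i$ are the unperturbed charges. At a cost of the same kind, we replace
the ratios of the charges by their limits $1:1$ and $4:2:1$.

\medskip\noindent\emph{Step 3. Pairs on the same line.}
Here we may put $\beta=1/4$, at the cost $o(1)E$. For $|k|\leq\pi$,
\[
\sum_{n\geq1}\frac{|1-e^{ikn}|^2}{n^2}=\pi|k|-\frac{k^2}2,\qquad
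\sum_{x\in\frac12+\Z}\frac{e^{ikx}}{x^2}=\pi^2-\pi|k| .
\]
So a row of unit charges and unit spacing contributes to~\eqref{high} the symbol
$\pi|k|(1-\chi)-k^2/2$ on each of its sheets.

For a crowded line, we add the contributions of the three sheets that contain
one of its two rows, and rescale both rows to unit spacing. With $t=\pi-|k|$, the
symbol of the full kernel $x^{-2}$, acting on $(\hat\phi_\sB,\hat\phi_\sC)$, is
\begin{equation}\label{matrix}
\begin{pmatrix}2\pi^2-4t^2&2\pi t\\ 2\pi t&-\pi^2-t^2\end{pmatrix}.
\end{equation}
The condition $\phi=\phi^+$ means $\hat\phi_\sC=b\,\hat\phi_\sB$, where
$b=\sin(t/2)\in[t/\pi,1]$. The value of~\eqref{matrix} on $(1,b)$ is concave in
$b$. It is $2\pi^2-t^2-t^4/\pi^2$ at $b=t/\pi$ and $(\pi-t)(\pi+5t)$ at $b=1$.
Hence it is at least $\pi|k|$, and it equals $6\pi|k|+O(k^2)$ near $k=0$. Passing
to $K_{xx}$ subtracts $\pi|k|\chi$ times $4$, $(2-b)^2$ and $b^2$ on the three
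sheets, each with its own rescaled cutoff.

By~\eqref{low}, the term $P/2$ gives back $c\chi k^2/k_0$ for each subtracted
$\pi|k|\chi$, up to errors in $\alpha$ already discussed. For small $k_0$, each
resulting symbol is at least $ck^2$ on $[-\pi,\pi]$. Thus $P/2$ and the pairs on a
common line contribute together at least $cE$.

\medskip\noindent\emph{Step 4. Pairs on different lines.}
Take two rows of one sheet which are $m\geq1$ lines apart. Divide them into
arithmetic progressions whose step is their least common period. Their
contribution is $\sum_k\av{M(k)\hat\phi,\hat\phi}$, where $\hat\phi$ has one
component for each progression, transformed at the true positions, and
$\|M\|_{C^2}\leq C(k_0)e^{-k_0m\lambda/8}$. Both rows are symmetric under
$x\mapsto-x$, so the form $M'(0)$ vanishes on vectors that are constant on each
row. Moreover, $E$ controls $k\hat\phi$ and the differences between components of
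the same row. We may therefore replace $M(k)$ by $M(0)$, at the total cost $o(1)E$.

The form $M(0)$ is a sum of terms $\Theta|\hat\phi_a-\hat\phi_b|^2$. For two
progressions of step $1$ and horizontal offset $x$,
\[
\Theta=c_ac_b\operatorname{Re}\sum_{n\in\Z}\frac1{(x+n+im\lambda/2)^2}
=-4\pi^2c_ac_b\sum_{l\geq1}l\,q^{lm}\cos2\pi lx ,
\]
and for step $1/2$ we have $\Theta=O(q^{2m})$. By Lemma~\ref{balance}, there are
three possibilities:
\begin{enumerate}
\item $m=1$ and the sheet does not carry $\sB$. The charges are opposite and
$x=0$, so $\Theta\geq cq$.
\item $m=1$ and the rows belong to $\sA$ and $\sB$. Then
\[
\Theta=32\pi^2(q\cos2\pi\beta+2q^2\cos4\pi\beta)+O(q^3)=192\pi^2q^2+O(q^3).
\]
\item In all other cases, $|\Theta|\leq Cq^{\max(m,2)}$.
\end{enumerate}
Up to errors controlled by $E$, the norm of $\hat\phi_a-\hat\phi_b$ is the
$L^2$ distance between the linear interpolants of $\phi$ on the two rows. On a
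crowded line the two interpolants agree up to such an error. Two rows in item~3
with $m\leq2$ are thus joined by a short chain of pairs from item~1, taken in the
same sheet or in the nearest sheets not carrying $\sB$. If $m\geq3$, they are
joined by a chain of $O(m)$ pairs from items~1 and~2. By the triangle
inequality, the terms of item~3 are absorbed when $q$ is small. We obtain
\[
Q(\alpha,\phi,0)\geq\tfrac12P+cE+c\sum L_j\alpha_i^2+c(\lambda)\sum_j\mathcal S_j(\phi,0).
\]

\noindent\emph{Step 5. The terms containing $\psi$.}
The function $\psi$ is supported on the crowded points. In $Q(0,\psi,0)$, pairs on
a common line contribute at most $-c\sum\psi_i^2$, by the last entry
of~\eqref{matrix}. The other pairs contribute $o(1)\sum\psi_i^2$, because
$\sum_{m\geq1}|k|e^{-|k|m\lambda}\leq1/\lambda$. By~\eqref{trace},
$Q(0,0,\psi)\geq c\sum\psi_i^2$ when $\delta_0$ is small.

The two sheets carrying $\sC$ are symmetric about each crowded line. So the mixed
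term is a sum of terms $2c_i\psi_i\,\partial_y\varphi(p_i)$, to which the line of
$p_i$ itself does not contribute. By~\eqref{low}, its low frequency part is at
most $C(k_0P\sum\psi_i^2)^{1/2}$. The kernel $K_{xy}$ is odd in $x$, and every row
of these sheets is symmetric about the abscissa of $p_i$. Hence the rest is at most
$o(1)(E+\sum\alpha_i^2)^{1/2}(\sum\psi_i^2)^{1/2}$. Both parts are absorbed, and
this proves~\eqref{goal}.
\end{proof}

We now reduce $\cL U=Y$ to an equation for $Q$. Choose $\alpha^0$ so that each
function $f_j^0=f_j-2\pi\sum_{I_j}e_{ij}\alpha_i^0\omega_i$ has mean zero, and put
\[
X=(\alpha-\alpha^0,\xi),\qquad
y_j=\theta_j\av{Y}_j+\|f_j^0\|_{-1}+\Big(L_j\sum_{I_j}|\alpha_i^0|^2\Big)^{1/2}.
\]
Eliminate $v$ as before. Up to the choice of an additive constant in each $v_j$,
the system says that $X$ is neutral and that, for all finitely supported neutral $X'$,
\begin{equation}\label{reduced}
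Q(X,X')=\sum_j\ell_j(X'),\qquad |\ell_j(X')|\leq Cy_j[X']_j .
\end{equation}
Let $\av U_j'$ be $\av U_j$ without the term $\|v_j\|_{C^0}$. The energy estimate
and the local Schauder estimates for the Laplacian with jumps across circles,
followed by the second equation, give
\begin{equation}\label{recover}
\begin{gathered}
\theta_j\av U_j'\leq C([X]_j+y_j),\\
\|v_{j+1}-v_j\|_{L^2}\leq C\ba_jL_j\big(\av U_j'+\av U_{j+1}'\big)+C\ba_j\av Y_j .
\end{gathered}
\end{equation}

All our estimates for~\eqref{reduced} come from one inequality of Caccioppoli
type. For a weight $w_j\geq0$, let $wX$ be $X$ multiplied by $w_j$ on level $j$,
and let $w_j'=\max_{|l-j|\leq3}|w_l-w_j|$.

\begin{lemma}\label{cacc}
Suppose that $w$ is eventually constant, that $wX\in\cV$, and that~\eqref{reduced}
holds for $X'=w(wX)^*$. Then
\[
\sum_jw_j^2[X]_j^2\leq C\sum_j\Big((w_j+w_j')^2y_j^2+w_j'^{\,2}Z_j(X)^2\Big).
\]
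\end{lemma}

\begin{proof}
Let $V=(wX)^*$. On sheet $j$, the field $wX-w_jX$ is supported on level $j-1$, so
$[wX-w_jX]_j\leq C|w_j-w_{j-1}|Z_{j-1}(X)$, and likewise for $V$. Hence
\[
|Q_j(wX,V)-Q_j(X,wV)|\leq C|w_j-w_{j-1}|\big(Z_{j-1}(X)[V]_j+[X]_jZ_{j-1}(V)\big).
\]
The diagonal term cancels on the left, so on the right $[X]_j$ may also be
replaced by $C(Z_j(X)+Z_{j-1}(X))$. Now use Lemma~\ref{coercive} for $Q(wX,V)$,
equation~\eqref{reduced} for $Q(X,wV)$, and the Cauchy--Schwarz inequality.
\end{proof}

Mean square bounds do not control the nonlinear terms, so we also estimate
horizontal differences. For $n\geq1$, let $M_n=(J_n+J_{n+1})/2$ and
$\tau_n(j)=\max(0,\min(j-M_n,\,M_{n+2}-j))$. Let $D_n^\nu$ denote iterated
differences along the two generators of $\Lambda_n$. For unknowns and for data, define
\[
\|U\|^2=\sum_j\ve_j^{-6}\Big(\av U_j^2+\sum_{n\geq1}\ \sum_{|\nu|=1,2}
\tau_n(j)^{2|\nu|}\av{D_n^\nu U}_j^2\Big).
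\]

\begin{lemma}\label{inverse}
There is a linear solution operator for $\cL U=Y$ with $\|U\|\leq C\|L^{1/2}Y\|$.
Moreover, every $U$ satisfies $|U|_i\leq C\ve_j\|U\|$ for $i\in P_j$.
\end{lemma}

\begin{proof}
For $i\in P_j$, let $2\pi\alpha_i^0$ be the integral of $\sum_{l\leq j}f_l$ over
the Voronoi cell of $p_i$. The Poincar\'e inequality on the cells gives
\[
y_j\leq C\theta_jL_j^{1/2}\Big(\av Y_j+\frac1j\sum_{l\leq j}\av Y_l\Big).
\]
By Lemma~\ref{coercive} and the Lax--Milgram theorem, \eqref{reduced} has a unique
solution in $\cV$. Apply Lemma~\ref{cacc} with $w_j=\min(\ve_j^{-4},t)$. Since
$w_j'\leq Cw_j/(n_0j)$, the last term is absorbed using~\eqref{hardy} for $wX$.
Let $t\to\infty$. The weights $\ve_j$ and $L_j$ vary slowly, so Hardy's inequality
and~\eqref{recover} bound $\sum\ve_j^{-6}\av U_j'^{\,2}$. Also
by~\eqref{recover}, $v_j$ converges in $L^2$ to a constant, which we take to be
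zero. Summing the differences from infinity, with
$\ba_lL_l\leq C\ve_l^2L_l/l$, and using Hardy's inequality again, we bound
$\sum\ve_j^{-6}\av U_j^2$.

For $|\nu|\geq1$, we have $\cL D_n^\nu U=D_n^\nu Y$ near the support of $\tau_n$.
Write $D_n^\nu=D_nD_n^{\nu'}$ with $|\nu'|=|\nu|-1$. A difference has mean zero,
and $\|D_nf\|_{-1}\leq Cd_j\|f\|_{L^2}$. So for this equation we may take
$\alpha^0=0$, and then
\[
y_j\leq C\theta_j\big(\av{D_n^\nu Y}_j+j^{-1}\av{D_n^{\nu'}Y}_j\big),\qquad
Z_j\leq C\theta_j\av{D_n^{\nu'}U}_j .
\]
Apply Lemma~\ref{cacc} with $w=\tau_n^{|\nu|}$, first for $|\nu|=1$ and then for
$|\nu|=2$. Since $\tau_n\leq Cj$ and $w'\leq C(1+\tau_n)^{|\nu'|}$, the right side
involves only the data and terms already bounded. The height term of
$D_n^\nu U$ is at most $C\ba_j\ve_j^{-1/2}\av{D_n^{\nu'}U}_j$, and
$j\ba_j\leq C\ve_j^2$. Summing over $n$ proves the first claim.

On a cycle of length $M$, one has
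$\max|f|\leq\operatorname{mean}|f|+M\operatorname{mean}|Df|$ for $f$ with values in
any normed space. Apply this in both directions of $\Lambda_n/\Lambda$, for $j$ in
stage $n+1$. There $\tau_n(j)\geq cj$ and $M=2^n\leq Cj/\ve_j$, which gives the
second claim. In stages $0$ and $1$ the levels have boundedly many points.
\end{proof}

\section{Proof of Proposition~\ref{stack}.}

By Lemma~\ref{surface}, we have to solve $\cN(U)=0$. The error $\cN(0)$ is too
large for Lemma~\ref{inverse}, so we first remove its locally periodic part.

Call $U$ \emph{piecewise periodic} if, for each $n\geq1$, it is
$\Lambda_n$-invariant on the levels $j\geq M_n$ and on the sheets $j>M_n$. Let $\Pi$
average the equations of each level and each sheet over the corresponding group.

\begin{lemma}\label{periodic}
There is a piecewise periodic $U_0$, with $|U_0|_i\leq C/L_j$ for $i\in P_j$, such
that $\cN(U_0)$ is represented by a datum $Y_0$ with $\|L^{1/2}Y_0\|\to0$ as $s\to0$.
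\end{lemma}

\begin{proof}
We first solve $\Pi\cL U=\Pi Y$ among piecewise periodic $U$. After averaging, the
sheet data have boundedly many necks per period. We may therefore take
$\alpha^0$ constant on each level, and $y_j$ has the same bound as in
Lemma~\ref{inverse}. The equation becomes~\eqref{reduced} on the subspace of
piecewise periodic fields, which is preserved by weights and by $X\mapsto X^*$.
On this subspace,
\begin{equation}\label{poincare}
Z_j(X)\leq C[X]_j ,
\end{equation}
since $\alpha$ and $\xi$ have mean zero over a period. Lemma~\ref{cacc}, applied with
truncations of $e^{-\eta|j-l|}$ for a small fixed $\eta>0$, now gives
\[
[X]_l^2\leq C\sum_je^{-2\eta|j-l|}y_j^2 .
\]
This extends the solution operator from finitely supported to bounded $y$. We
normalize the heights by $v_j\to0$. By~\eqref{series} and~\eqref{recover},
\[
\sup_j\max_{P_j}L_j|U|_i\leq C\sup_j\max_{P_j}L_j^{3/2}|Y|_i .
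\]

The same procedure solves $\Pi\cL U=-\Pi\cM(0)$ with $|U|_i\leq C/L_j$. Indeed,
$\cM_1(0)=0$. By Lemma~\ref{balance} and~\eqref{poincare}, $\cM_3(0)$ contributes
$O(\theta_j/j)$ to $y_j$, and only for $j\geq n_0$. On each level, $\cM_2(0)$ is a
constant $O(\ba_jL_j)$ plus a term $O(\ba_j)$ of sum zero. The constant changes only
the heights, by $O(\ve_jL_j)$. The other term is cancelled by the diagonal part of
$Q$ applied to a neutral $\alpha=O(\ba_j/L_j)$, at the cost $O(\theta_j/L_j)$ in $y_j$.

On the set $|U|_i\leq C/L_j$, Lemma~\ref{structure} gives $\cR=O(L_j^{-2})$ and
$\cR'=O(L_j^{-1})$, while the inverse loses only $L_j^{1/2}$. The contraction
principle yields $U_0$ in this set with $\Pi\cN(U_0)=0$. By locality,
$\cN(U_0)$ vanishes except on the levels $M_n$ and the sheets $M_n+1$.

To estimate it there, let $U'$ be the difference between $U_0$ and its translate
by a vector of $\Lambda_n$. This difference is neutral, and it vanishes on the
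levels $j\geq M_n$ and on the sheets $j>M_n$. On the levels $J_n+2\leq j<M_n$ and
on their sheets, it solves $\cL U'=Y'$, where $Y'$ is locally $O(|U'|/L_j)$. The
functions $f_j$ and $v_j$ in $Y'$ and $U'$ have mean zero over a period. So we may
take $\alpha^0=0$, and $\av{U'}_j\leq C\av{U'}_j'$.

Apply Lemma~\ref{cacc} with $w_j=e^{\eta(j-J_n)}$ for $J_n+8\leq j\leq M_n+8$ and
$w_j=0$ otherwise. With~\eqref{recover} and~\eqref{poincare} we get
\[
\sum_jw_j^2\av{U'}_j^2\leq C+C\big(\eta^2+L_{J_n}^{-2}\big)\sum_jw_j^2\av{U'}_j^2 .
\]
For small $\eta$, it follows that $U'=O(e^{-cJ_n})$ near $j=M_n$. Hence
$\cN(U_0)=(1-\Pi)\cN(U_0)$ is a datum of size $O(J_ne^{-cJ_n})$ there. Since
$\sum_nJ_n^Ce^{-cJ_n}\to0$ as $s\to0$, the lemma follows.
\end{proof}

We now look for an exact solution $U_0+V$, that is, a solution of
\begin{equation}\label{fixed}
\cL V=-Y_0-\Phi(V),\qquad \Phi(V)=\cR(U_0+V)-\cR(U_0).
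\end{equation}
Let $\|V\|,\|V'\|\leq1$. By Lemma~\ref{inverse}, $V$ and $V'$ are $O(\ve_j)$ at every
point of level $j$. We claim that
\begin{equation}\label{lip}
\|L^{1/2}(\Phi(V)-\Phi(V'))\|\leq
C\sup_j\big(L_j^{-1/2}+\ve_jL_j^{1/2}\big)\,\|V-V'\| .
\end{equation}

For the terms without differences, this follows from Lemma~\ref{structure}. The same
bound covers the differences wherever $\tau_n(j)\leq3$. Elsewhere $U_0$ is
$\Lambda_n$-invariant, so $\Phi$ commutes with $\Lambda_n$, and we apply the discrete
chain rule. The terms in which all differences fall on $V-V'$ carry the factor
$\cR'=O(1/L_j)$. Every other term carries an undifferentiated factor $V-V'$, or a
product of two first differences. For such products we use
\[
\big(\operatorname{mean}|Df|^4\big)^{1/2}\leq
C\max|f|\,\big(\operatorname{mean}|D^2f|^2\big)^{1/2}.
\]
This holds for $f$ with values in any normed space. Indeed,
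$|Df|\leq2k^{-1}\max|f|+k\,\mathbf M|D^2f|$ for all integers $k\geq1$, where
$\mathbf M$ is the maximal function on the cycle, and one optimizes in $k$. So each
of these terms gains a factor $\ve_j$ from the pointwise bound in
Lemma~\ref{inverse}, and~\eqref{lip} follows.

The constant in~\eqref{lip} tends to zero with $s$. By Lemmas~\ref{inverse}
and~\ref{periodic} and the contraction principle, \eqref{fixed} has a solution with
$\|V\|\leq1$. Then $\cN(U_0+V)=0$ and $|U_0+V|_i\leq C/L_j\leq c_0$.
Lemma~\ref{surface} completes the proof of Proposition~\ref{stack}.\qed

\end{document}
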